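\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{remark}{Remark}

\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\eps{\varepsilon}
\def\lle{\preccurlyeq}
\def\sumf{\sideset{}{^\flat}\sum}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\DeclareMathOperator{\Cl}{Cl}

\title{An error term below the square root for counting $D_4$-quartic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that there are $CX+X^{1/2}P(\log X)+O(X^{61/126+\eps})$ quartic fields of type $D_4$ with $|\Delta_K|\leq X$, where $P$ is a quadratic polynomial. This sharpens the estimate $CX+O(X^{5/8+\eps})$ of McGown and Tucker. In mean square we obtain the exponent $7/16$.
\end{abstract}

\section{Introduction}

Write $N_n(G,X)$ for the number of isomorphism classes of degree $n$ fields $K$ with $|\Delta_K|\leq X$ whose Galois closure has group $G$. Cohen, Diaz y Diaz, and Olivier (see~\cite{CDO1}) showed that $N_4(D_4,X)\sim CX$, where
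$$
C=\frac12\sum_{[k:\Q]=2}\frac{\operatorname{Res}_{s=1}\zeta_k(s)}{2^{r_2(k)}\Delta_k^2\,\zeta_k(2)}\,.
$$
Our subject is the error in this approximation. The main result gives an expansion whose error is smaller than $X^{1/2}$ by a power of $X$.

\begin{theorem}\label{T:1}
There is a quadratic polynomial $P$, with leading coefficient $-\frac{23}{720}\prod_p(1+\frac3p)(1-\frac1p)^3$, such that
$$
E(X):=N_4(D_4,X)-CX-X^{1/2}P(\log X)\ll X^{\frac12-\frac1{63}+\eps}\,.
$$
\end{theorem}

The error term in~\cite{CDO1} is $O(X^{3/4+\eps})$, and McGown and Tucker (see~\cite{MT}) reduced it to $O(X^{5/8+\eps})$. The computations in~\cite{CDO2} led to the conjecture $O(X^{1/2+\eps})$, which Theorem~\ref{T:1} contains. Like these authors, we begin by counting towers of quadratic extensions.

Two things stand in the way of an exponent below $1/2$. The first is that the generating series involves $1/\zeta_k(2s)$ for every quadratic field $k$. Here we quote the recent theorem that no Dirichlet $L$-function vanishes for $\Re s>7/8$ (see the preprint~\cite{OAI}, and also~\cite{Liu1}). The second is the sharp cutoff, for which we prove the following mean value estimate.

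\begin{theorem}\label{T:mean}
Fix a real $\lambda\neq-1$ and smooth functions $w_1,w_2$ supported in $[\frac12,2]$. Let $\xi(n,m)$ have period $q$ in each variable, vanish for even $m$, and satisfy $|\xi|\leq1$. Let $N,T\geq1$, $M\geq\frac12$, and $\max(1/N,1/T)\leq\beta\leq1$. With $Y=(1+N/T)/(\beta M)$, we have
\begin{multline*}
\frac1T\int_{-T}^T\Big|\sum_{n,m}\xi(n,m)\leg nm(nm^\lambda)^{it}w_1\Big(\frac nN\Big)w_2\Big(\frac mM\Big)\Big|^2dt\\
\ll(qMNT)^\eps M^2N\Big(Y+\beta^{3/2}\sqrt{qN(M+N)(1+Y)}\Big)\,.
\end{multline*}
\end{theorem}

For $M=N=T$ and bounded $q$, the choice $\beta=T^{-4/5}$ gives $T^{14/5+\eps}$. The quadratic large sieve, which Blomer applied to such sums in~\cite{Bl}, gives $T^{3+\eps}$, and this corresponds exactly to an error of $X^{1/2+\eps}$.

A zero $\rho$ of $\zeta_k$ makes $1/\zeta_k(2s)$ singular at $\rho/2$, so the natural goal allowed by the half-plane $\Re s>7/8$ is $E(X)\ll X^{7/16+\eps}$. We have not been able to prove this for every $X$, but we do prove it on average.

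\begin{theorem}\label{T:3}
We have $\displaystyle\Big(\frac1X\int_X^{2X}|E(x)|^2dx\Big)^{1/2}\ll X^{7/16+\eps}$.
\end{theorem}

Proofs of the Riemann hypothesis for all Dirichlet $L$-functions (GRH) have very recently been posted (see~\cite{Liu2,AC}). We have not checked them, and so we keep GRH as a hypothesis in our last result. It is used nowhere else.

\begin{theorem}\label{T:4}
GRH implies $E(X)\ll X^{\frac12-\frac1{42}+\eps}$.
\end{theorem}

Related work treats other base fields (see~\cite{BFSV,MT}) and smoothed counts with splitting conditions (see~\cite{ST}). Alberts and Bucur (see~\cite{AB}) apply multiple Dirichlet series and Bochner's tube theorem to the present problem, as we do in \S\ref{S:cont}, and obtain the exponent $15/22$.

\section{Initial setup}

We write $s=\sigma+it$ and $\chi_m=\leg{\cdot}{m}$. The letter $\psi$ denotes a character modulo $8$, with $\psi_0$ principal, and $a$ denotes an odd class modulo $8$. A flat restricts a sum to odd squarefree positive integers, and a tilde denotes a Mellin transform. Fix a smooth decreasing function $U$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and put $W(y)=U(y)-U(2y)$. Then $\sum_RW(y/R)=1$ for $y\geq1$, where $R=1,2,4,\dots$.

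\subsection{The generating series}

Define
$$
\Phi(s)=\sum_{[k:\Q]=2}|\Delta_k|^{-2s}\Big(1+\sum_{[K:k]=2}N(\Delta_{K/k})^{-s}\Big)=\sum_n\frac{\Phi_n}{n^s}\,.
$$
By Corollary~2.2 of~\cite{CDO1} (see also \S2 of~\cite{MT}),
\begin{equation}\label{E:fields}
\sum_{n\leq X}\Phi_n=2N_4(D_4,X)+3N_4(V_4,X)+N_4(C_4,X)+N_2(C_2,X^{1/2})\,.
\end{equation}
Up to $O(X^{1/3+\eps})$, the last two terms are constant multiples of $X^{1/2}$, and $N_4(V_4,X)$ is $X^{1/2}$ times a quadratic polynomial in $\log X$ with leading coefficient
$$
c_V=\frac{23}{960}\prod_p\Big(1+\frac3p\Big)\Big(1-\frac1p\Big)^3=\frac{23}{3072}\,\Pi
$$
(see~\cite{OW,CDO2}). Here $\Pi$ is the same product taken over odd $p$.

\begin{lemma}\label{L:formula}
We have $\Phi(s)=L(2s,\psi_0)^{-1}\sum\omega(s)\Psi(s)$, summed over the $256$ tuples $(\psi_1,\psi_2,a_1,a_2)$, where
$$
\Psi(s)=\sum_{m_i\equiv a_i\,(8)}\frac{\mu^2(m_1m_2)}{(m_1m_2)^{2s}}\,
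\frac{L(s,\psi_1\chi_{m_1})L(s,\psi_2\chi_{m_2})}{L(2s,\psi_1\psi_2\chi_{m_1m_2})}\,,
$$
the term $m_1=m_2=1$ being omitted if $\psi_1=\psi_2$. Each $\omega(s)$ is a polynomial in $2^{-s}$, and $\sum\omega(1/2)=23$.
\end{lemma}

\begin{proof}
For quadratic $k$, Theorem~1.1 of~\cite{CDO1} (or Lemma~1 of~\cite{MT}) gives
$$
1+\sum_{[K:k]=2}N(\Delta_{K/k})^{-s}=\frac{2^{r_1(k)+r_2(k)}}{16^s\zeta_k(2s)}\sum_{\mathfrak d\mid2}N(\mathfrak d)^{2s-1}\sum_\chi L_k(s,\chi)\,,
$$
where $\chi$ runs over the characters of the ray class group $\Cl_{\mathfrak d^2}(k)$ with $\chi^2=1$. Such a $\chi$ belongs to a possibly trivial extension $k(\sqrt\alpha)$, unramified at infinity, with discriminant $\mathfrak f\mid\mathfrak d^2$. Then $\alpha$ is totally positive with even valuation everywhere, so its norm is a square. By Hilbert's Theorem~90 we may take $\alpha\in\Q$. Hence $k=\Q(\sqrt{d_1d_2})$ and $\alpha=d_1$ for a unique unordered pair of distinct squarefree integers. Conversely, such a pair gives an extension unramified outside $2$ exactly when $d_1,d_2$ share no odd prime and are not both negative.

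Squarefree integers $d$ correspond to pairs $(\psi,m)$ through $\leg dn=\psi\chi_m(n)$ for odd $n>0$. The sixteen values of $(\psi,m\bmod8)$ match the sixteen choices of a sign and a $2$-adic square class for $d$. The odd Euler factors now give the stated formula, with $\omega=\frac12\omega_\infty\omega_2$. Here $\omega_\infty=4,2,2,0$ for the four pairs of signs, and, if $2^e\,\|\,\Delta_k$,
$$
\omega_2(s)=2^{-(2e+4)s}\sum_{\substack{\mathfrak d\mid2\\\mathfrak f\mid\mathfrak d^2}}N(\mathfrak d)^{2s-1}
\prod_{\mathfrak p\mid\mathfrak d}\big(1-N(\mathfrak p)^{-2s}\big)
\prod_{\substack{\mathfrak p\mid2\\\mathfrak p\nmid\mathfrak d}}\Big(1+\frac{\chi(\mathfrak p)}{N(\mathfrak p)^{s}}\Big)\,.
$$
The ideal $\mathfrak f$ is Galois stable, with norm $|\Delta_{\Q(\sqrt{d_1})}\Delta_{\Q(\sqrt{d_2})}/\Delta_k|$. Put $s=1/2$, fix $k\otimes\Q_2$, and sum over the eight classes of $d_1$. Listed by increasing $N(\mathfrak d)$, the terms of the sum over $\mathfrak d$ give $3+1+1+1$ if $2$ splits, $3+3$ if $2$ is inert, $4+2+4$ for the two algebras with $e=2$, and $4+4+4$ for the four with $e=3$. Therefore
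$$
\sum\omega(1/2)=\tfrac12\cdot8\cdot\tfrac14\left(6+6+2\cdot\tfrac{10}4+4\cdot\tfrac{12}8\right)=23\,.\qedhere
$$
\end{proof}

\subsection{Analytic tools}

By Littlewood's argument (see \S14.2 of~\cite{Ti}), the zero-free half-plane of~\cite{OAI} gives, for any $\chi$ modulo $q$,
\begin{equation}\label{E:zf}
1/L(s,\chi)\ll(q(2+|t|))^\eps\qquad(\sigma\geq7/8+\eps)\,.
\end{equation}
Mellin inversion then shows that
\begin{equation}\label{E:mob}
\sum_r\mu(r)\chi(r)r^{it}W(r/R)\ll R^{7/8}(qR(2+|t|))^\eps\,.
\end{equation}
Heath-Brown's large sieve (Theorem~1 of~\cite{HB}) states that
\begin{equation}\label{E:HB}
\sumf_{m\leq M}\Big|\sumf_{n\leq N}c_n\leg nm\Big|^2\ll(MN)^\eps(M+N)\sum|c_n|^2\,,
\end{equation}
and by reciprocity the symbol may be inverted. Let $\chi$ run over the real primitive characters of conductor at most $Q$, and let $T\geq\max(1,|t|)$. Then
\begin{align}
\label{E:M4}\sum_\chi|L(\tfrac12+it,\chi)|^4&\ll(QT)^{1+\eps}\,,\\
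\label{E:M1}\sum_\chi|L(s,\chi)|^2&\ll(QT)^\eps(Q+\sqrt{QT})&&(\sigma\geq\tfrac12,\ |s-1|\geq\tfrac14)\,,\\
\label{E:M2}\frac1T\int_{-T}^T\sum_\chi|L(s,\chi)|^2dt&\ll(QT)^\eps Q&&(\tfrac12\leq\sigma\leq\tfrac34)\,.
\end{align}
The first bound is Theorem~2 of~\cite{HB}. The second follows from (\ref{E:HB}) and the approximate functional equation. The third follows from the second if $T\leq Q$, and from the mean value theorem for Dirichlet polynomials if $T\geq Q$.

Finally, Lemma~1 of~\cite{FI} shows that for fixed $\lambda\neq0$,
\begin{multline}\label{E:FI}
\#\{n,n'\asymp N,\ m,m'\asymp M:\ n/n'-(m'/m)^\lambda\ll1/T\}\\
\ll(MN)^{1+\eps}+M^2N^2/T\,.
\end{multline}

\section{Continuing the generating series}\label{S:cont}

In this section we continue $\Phi(s)$ to $\sigma>7/16$. ``Polynomial growth'' always refers to the imaginary parts of the variables, with an absolute exponent.

\subsection{A double Dirichlet series}

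Fix $\psi$ and $a$. For squarefree $m\equiv a\pmod8$ the functional equation reads
\begin{equation}\label{E:FE}
L(s,\psi\chi_m)=\gamma(s)m^{1/2-s}L(1-s,\psi\chi_m)\,,
\end{equation}
$$
\gamma(s)=\Big(\frac f\pi\Big)^{1/2-s}\frac{\Gamma(\frac{1-s+\mathfrak a}2)}{\Gamma(\frac{s+\mathfrak a}2)}\cdot\frac{1-\nu2^{-s}}{1-\nu2^{s-1}}\,,
$$
where $f\in\{1,4,8\}$, $\mathfrak a\in\{0,1\}$, and $\nu\in\{0,\pm1\}$ depend only on $\psi$ and $a$. For odd $j$ and odd squarefree $r,l$, put
$$
G_{j,l}(w)=\sumf_{\substack{m\equiv a\,(8)\\l\mid m}}\frac{\chi_m(j)}{m^w}\,,\qquad
Z_{r,l}(s,w)=\sumf_{\substack{m\equiv a\,(8)\\l\mid m}}\frac{\chi_m(r)L(s,\psi\chi_m)}{m^w}\,.
$$
Detecting the congruence by characters writes $G_{j,l}$ as a combination of four products $\theta(l)l^{-w}\prod_{p\nmid l}(1+\theta(p)p^{-w})$. Here $\theta$ is real, and the odd part of its conductor is the squarefree part of $j$. For $\Re w\geq\frac12+\eps$ each product is $L(w,\theta)$ times a holomorphic function of size $O(l^{\eps-\Re w})$. Consequently, in this range,
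\begin{equation}\label{E:G}
l^{2\Re w-\eps}\sum_{j\leq Q,\ j\text{ odd}}|G_{j,l}(w)|^2\quad\text{obeys the bounds (\ref{E:M1}) and (\ref{E:M2}).}
\end{equation}
There is a pole at $w=1$ only if $j$ is a square prime to $l$. Its residue is $\pi^{-2}\prod_{p\mid j}\frac p{p+1}\prod_{p\mid l}\frac1{p+1}$. We now use the convexity method of~\cite{DGH}.

\begin{lemma}\label{L:Z}
The function $H_{r,l}=(s-1)(w-1)(s+w-\frac32)Z_{r,l}(s,w)$ is holomorphic for $0<\sigma<1$ and $\Re w>1-\sigma/2$. For small $\eta>0$ and $1-\sigma/2+\eta\leq\Re w\leq5$ we have, with polynomial growth,
$$
\sumf_{r\leq R}|H_{r,l}(s,w)|^2\ll R^{1+\eps}l^{-1-\eta}\,.
$$
The residues of $Z_{r,l}$ at $w=1$ and $w=\frac32-s$ are $\psi(r)\rho_{r,l}(s)$ and $\gamma(s)\psi(r)\rho_{r,l}(1-s)$. Here $\rho_{r,l}=0$ if $(r,l)>1$, and otherwise
$$
\rho_{r,l}(s)=\frac{L(2s,\psi_0)}{\pi^2}\prod_{p\mid r}\frac{p^{1-s}}{p+1}\prod_{p\mid l}\frac{1-p^{-2s}}{p+1}\prod_{p\nmid2rl}\Big(1-\frac{p^{-2s}}{p+1}\Big)\,.
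$$
\end{lemma}

\begin{proof}
We work inside $-1<\sigma<2$, $\Re w<6$, with $\eps$ small compared to $\eta$. For $\Re w>4$ the bound holds trivially. For $\sigma>1+\eps$ and $\Re w>\frac12+\frac23\eta$, it follows from $Z_{r,l}=\sum_n\psi(n)n^{-s}G_{nr,l}(w)$, Cauchy's inequality, and (\ref{E:G}). By (\ref{E:FE}),
$$
Z_{r,l}(s,w)=\gamma(s)Z_{r,l}(1-s,s+w-\tfrac12)\,,
$$
so it also holds for $\sigma<-\eps$ and $\Re(s+w)>1+\frac23\eta$. These three tubes have a connected union, whose convex hull contains the stated region.

By Bochner's theorem a holomorphic function on the union extends to the hull. The extension takes no new value $c$, as one sees by extending the reciprocal of the function minus $c$. Apply this to $\sum_rc_rH_{r,l}/((s+9)(w+9))^A$, with $\sum|c_r|^2=1$ and $A$ a large constant. The bound follows by duality.

For $\sigma>1$ the residue at $w=1$ comes from the terms where $n/r$ is a square, and these sum to $\psi(r)\rho_{r,l}(s)$. Analytic continuation and the functional equation give the remaining assertions.
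\end{proof}

\subsection{The reciprocal $L$-function}

Next we improve (\ref{E:mob}) on average, by the mollifier argument familiar from zero-density estimates.

\begin{lemma}\label{L:moll}
Let $1\leq D\leq4R^2$, $T=2+|t|$, and $0\leq\sigma\leq2$. Then
$$
\sumf_{m\leq D}\Big|\sum_r\mu(r)\psi\chi_m(r)r^{-s}W(r/R)\Big|^2\ll(DRT)^\eps D^{5/8}R^{7/4-2\sigma}T^{1/8}\,.
$$
\end{lemma}

\begin{proof}
The term $m=1$ is covered by (\ref{E:zf}). For $m>1$, let $M_m(z)$ be the sum of $\mu(r)\psi\chi_m(r)r^{-z}$ over $r\leq\sqrt D/4$, and put $F_m(z)=1-L(z,\psi\chi_m)M_m(z)$.

On $\Re z=1+\eps$, we apply (\ref{E:HB}) to dyadic pieces of the tail $1/L-M_m$ and obtain $\sum|F_m|^2\ll D^{1/2+\eps}$. On $\Re z=\frac12$, we apply (\ref{E:HB}) to $M_m^2$, after extracting square factors, and obtain $\sum|M_m|^4\ll D^{1+\eps}$. With (\ref{E:M4}) this gives $\sum|F_m|^2\ll D^{1+\eps}|z|^{1/2+\eps}$ there. The three lines theorem, applied to $e^{(z-z_0)^2}\sum c_mF_m(z)$, now yields
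$$
\sum|F_m(z_0)|^2\ll D^{5/8+\eps}|z_0|^{1/8+\eps}\qquad(\Re z_0=7/8+\eps)\,.
$$
Since $\sqrt D/4\leq R/2$, the sum over $r$ in the statement equals
$$
\frac1{2\pi i}\int\widetilde W(z)R^z\frac{F_m(s+z)}{L(s+z,\psi\chi_m)}\,dz\,.
$$
Take $\Re(s+z)=7/8+\eps$ and use (\ref{E:zf}).
\end{proof}

\begin{lemma}\label{L:cont}
The series $\Phi(s)$ continues meromorphically to $\sigma>7/16$, with polynomial growth for $\sigma\geq7/16+\eta$. Its only poles are a simple pole at $1$ with residue $2C$, and a triple pole at $\frac12$, where $\Phi(s)\sim\frac13c_V(s-\frac12)^{-3}$.
\end{lemma}

\begin{proof}
By (\ref{E:M1}), each $\Psi$ converges absolutely for $\sigma>\frac12$, $s\neq1$. The residue at $1$ is that of~\cite{CDO1}. So let $\frac7{16}+\eta\leq\sigma\leq0.51$. The term omitted from $\Psi$ is holomorphic here, and we restore it.

Put $m=m_1m_2$ and $\psi=\psi_1\psi_2$. For $\sigma>\frac12$, expand $1/L(2s,\psi\chi_m)$ as a sum over $r$ and insert
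$$
1=\sum_RW(r/R)U(m/R^2)+\sum_RW(r/R)(1-U(m/R^2))\,.
$$
This gives $\Psi=\Psi'+\sum_R\Psi_R$. By Cauchy's inequality, (\ref{E:M1}), (\ref{E:FE}), and Lemma~\ref{L:moll}, the terms of $\Psi'$ with given $R$ and $D/2<m\leq D$ have total size
$$
\ll(DR)^\eps D^{-2\sigma+\max(1/2,\,1-\sigma)+5/16}R^{7/8-2\sigma}\ll(DR)^{-\eta}\,,
$$
with polynomial growth. Thus $\Psi'$ is holomorphic in our strip.

Let $Y_r=\sum_l^\flat\mu(l)Z^{(1)}_{r,l}Z^{(2)}_{r,l}$, where $Z^{(i)}$ is formed with $(\psi_i,a_i)$. The sum over $l$ detects $(m_1,m_2)=1$, and converges by Lemma~\ref{L:Z}. Then
$$
\Psi_R(s)=\sum_r\frac{\mu(r)\psi(r)}{r^{2s}}W\Big(\frac rR\Big)\Big(Y_r(s,2s)-\frac1{2\pi i}\int_{(1)}\widetilde U(z)R^{2z}Y_r(s,2s+z)\,dz\Big)\,,
$$
so $(s-\frac12)^4\Psi_R(s)$ is holomorphic in the strip.

For $|s-\frac12|\geq\eta$, move the contour to $\Re z=-\frac1{16}$. This is allowed because $2\sigma-\frac1{16}>\frac{13}{16}$ and $1-\frac\sigma2<\frac{25}{32}$. The pole at $z=0$ cancels $Y_r(s,2s)$, and the new integral contributes $O(R^{7/8-2\sigma+\eps})$. Each term of the residue at $z=1-2s$ contains a factor $\rho_{r,l}(s)\ll r^{-\sigma}l^{\eps-1}$, multiplied by a Laurent coefficient of the other $Z^{(i)}_{r,l}$. We bound the latter by Cauchy's formula and Lemma~\ref{L:Z}, and get
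$$
\ll R^{1-2\sigma}R^{2(1-2\sigma)}R^{-\sigma+\eps}=R^{3-7\sigma+\eps}\,.
$$
Similarly, $z=\frac32-3s$ gives $R^{1-2\sigma}R^{3-6\sigma}R^{\sigma-1+\eps}=R^{3-7\sigma+\eps}$. All these exponents are negative. Hence $\sum_R(s-\frac12)^4\Psi_R$ converges locally uniformly, with polynomial growth. By the maximum principle it also converges for $|s-\frac12|\leq\eta$.

Only the terms $Y_r(s,2s)$ are singular at $\frac12$. Let $\rho^*_{r,l}$ be the residue of $\rho_{r,l}$ there. Evaluating $H_{r,l}(\frac12,1)$ along $w=1$ shows that $(s-\frac12)^2Z_{r,l}(s,2s)\to\psi(r)\rho^*_{r,l}/6$, with $\psi_i$ in place of $\psi$ for $Z^{(i)}$. Therefore $(s-\frac12)^4\Psi(s)$ tends to
$$
\frac1{36}\sumf_{r,l}\frac{\mu(rl)}r(\rho_{r,l}^*)^2
=\frac1{576\pi^4}\prod_{p>2}\frac{(p^2+p-1)^2-p^2-(p-1)^2}{p^2(p+1)^2}=\frac\Pi{36864}\,.
$$
Here the numerator equals $p^2(p+3)(p-1)$, and $\pi^{-2}=\frac18\prod_{p>2}(1-p^{-2})$. Since $1/L(2s,\psi_0)\sim4(s-\frac12)$, Lemma~\ref{L:formula} gives the coefficient $23\Pi/9216=c_V/3$.
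\end{proof}

\section{Sums of quadratic characters}\label{S:sums}

From now on $A\lle B$ means $A\ll X^{O(\eps)}B$, and all parameters are at most a fixed power of $X$. A quantity is negligible if it is $O(X^{-A})$ for every $A$.

\subsection{The Jacobi symbol along a line}

The first lemma is a form of the transformation law of the Jacobi symbol under $\mathrm{SL}_2(\Z)$, which goes back to Kubota (see~\cite{Ku}).

\begin{lemma}\label{L:line}
Let $h_0>0$ and $\alpha k_0+\alpha'h_0=1$. Fix $c\neq0$, and let $c_1$ be the odd part of $|c|$. The integer solutions of $h_0n-k_0m=c$ are
$$
n=k_0x+\alpha'c\,,\qquad m=h_0x-\alpha c\qquad(x\in\Z)\,.
$$
Whenever $m$ is odd and positive, $\leg nm=\iota(x)\leg x{c_1}$, where $\iota$ has period $8$ and $|\iota|\leq1$.
\end{lemma}

\begin{proof}
The parametrization is clear. Put $f=(h_0,c)$, $h_0=fh'$, $c=fc'$, and $m=fm'$. Then $n\equiv k_0x\pmod f$. Also $m'=h'x-\alpha c'$ is prime to $h'$, and $h'n\equiv c'\pmod{m'}$. Hence $\leg nm=\leg{k_0x}f\leg{h'c'}{m'}$. Let $h''$ and $c''$ be the odd parts of $h'$ and $|c'|$. By reciprocity, the last symbol equals $\leg{-\alpha c'}{h''}\leg{h'x}{c''}$ up to a sign depending only on $m'\bmod8$. Finally, $fc''=c_1$.
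\end{proof}

\begin{lemma}\label{L:fourier}
Let $c,c_1$ be as above, let $g\geq1$, and let $c_0$ be the product of the primes $p\nmid2g$ with $p\,\|\,c$. Let $f=\sum_{i=1}^I\xi_i\Omega_i$, where the $\xi_i$ have period $q$ and are bounded by $1$. Suppose that the $\Omega_i$ have total variation $O(1)$ and are supported in a common interval of length $L\geq|c|$. If $|f|\leq G$, then
$$
\sum_{x\in\Z}\leg{x(x+g)}{c_1}f(x)\ll L^{1+\eps}c_0^{-1/2}(qGI)^{1/2}\,.
$$
\end{lemma}

\begin{proof}
Use Weil's bound at the primes dividing $c_0$ and the trivial bound elsewhere. This shows that the complete sums of $\leg{x(x+g)}{c_1}e(jx/c_1)$ are at most $\tau(c_0)c_1c_0^{-1/2}$. By completion, the sum of $\leg{x(x+g)}{c_1}e(\theta x)$ over our interval is $\ll L^{1+\eps}c_0^{-1/2}$ for all real $\theta$. So it suffices to prove $\int_0^1|\hat f|\ll(qGI)^{1/2}\log2L$.

We follow the Bernstein--Zygmund argument for absolutely convergent Fourier series. For integers $y\geq1$,
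$$
\int_0^1|\hat f(\theta)|^2|e(qy\theta)-1|^2d\theta=\sum_x|f(x+qy)-f(x)|^2\ll GIqy\,.
$$
The set where $\frac1{4y}<\|q\theta\|\leq\frac1{2y}$ has measure $\frac1{2y}$, and on it $|e(qy\theta)-1|\geq1$. It therefore contributes $O((qGI)^{1/2})$. Sum over the powers of two $y\leq L$. The remaining set has measure $O(1/L)$, and is handled by $\sum|f|^2\ll GIL$.
\end{proof}

\subsection{Three mean value bounds}

Let $T\geq X^\eps$ and $D,K,R\geq1$. We always take $T/2\leq|t|\leq2T$, and write $\langle\cdot\rangle$ for the average over this range. For $\lambda\in\{2,-3\}$ and $w_1,w_2$ as in Theorem~\ref{T:mean}, put
\begin{align*}
S_m(t)&=\frac1{\sqrt K}\sum_n\psi\chi_m(n)n^{it}w_1(n/K)\,,\\
A_l(r,t)&=\frac1D\sumf_{\substack{m\equiv a\,(8)\\l\mid m}}\chi_m(r)m^{i\lambda t}w_2(m/D)S_m(t)\,,\\
B(t)&=\frac1R\sumf_{r\leq2R}\ \sumf_l|A_l(r,t)|^2\,.
\end{align*}
The implied constants below depend polynomially on finitely many derivatives of $w_1$ and $w_2$. Write $S_m$ as a Mellin integral of $L(z-it,\psi\chi_m)$ and move to $\Re z=\frac12$. The possible pole is negligible, since $T\geq X^\eps$. Thus (\ref{E:M1}) and (\ref{E:M2}) give
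\begin{equation}\label{E:S}
\sumf_{m\leq2D}|S_m(t)|^2\lle DT^{1/2}\,,\qquad\sumf_{m\leq2D}\langle|S_m|^2\rangle\lle D\,.
\end{equation}
We also fix a Schwartz function $\Lambda\geq0$ with $\Lambda\geq1$ on $[-1,1]$, such that $\hat\Lambda(y)=\int\Lambda(t)e^{ity}dt$ is supported in $[-1,1]$.

\begin{lemma}\label{L:B}
We have
\begin{align}
\label{E:a}\langle B\rangle&\lle1/D+1/R\,,\\
\label{E:b}\langle B\rangle&\lle K/D\,,\qquad B(t)\lle(K+\sqrt{KT})/D\,,\\
\label{E:c}\langle B\rangle&\lle1/D+1/K+(K/T)\min(D,R)^{-1/2}\,.
\end{align}
\end{lemma}

\begin{proof}
For (\ref{E:a}), apply (\ref{E:HB}) to the sum over $r$, and then use (\ref{E:S}). Each $m$ occurs for $\lle1$ values of $l$.

For (\ref{E:b}), apply Cauchy's inequality to the sum over $n$. Write the sum over $m$ as $\frac1{2\pi i}\int\widetilde w_2(z)D^zG_{nr,l}(z-i\lambda t)\,dz$ and move to $\Re z=\frac12+\eps$. The pole is again negligible. Now use (\ref{E:G}) with $Q=4KR$, and sum over $l\leq2D$.

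For (\ref{E:c}), fix $l$ and put $M=D/l$. Insert $\Lambda(t/2T)$ and expand the square. The contribution of $l$ is
$$
\ll\frac1{D^2K}\sumf_{m,m'}\varrho(mm')\,\mathcal N(m,m')\,,\qquad\varrho(j)=\frac1R\Big|\sumf_{r\leq2R}\chi_j(r)\Big|\,.
$$
Here $m,m'\asymp D$ are multiples of $l$, and $\mathcal N$ counts the $n,n'\asymp K$ with $n/n'-(m'/m)^\lambda\ll1/T$. These points lie in a parallelogram of area $O(K^2/T)$ centered at the origin. So either $\mathcal N\ll K^2/T$, or they are multiples of a single primitive vector of size $K_0\ll T/K$, in which case $\mathcal N\ll K/K_0$.

By (\ref{E:FI}), pairs $(m,m')$ of the second kind contribute
$$
\lle\max_{K_0\ll T/K}\frac K{K_0}\Big(K_0M+\frac{K_0^2M^2}T\Big)\ll KM+M^2
$$
to the sum. For the others, Cauchy's inequality and (\ref{E:HB}), with $m'$ fixed, give $\sum\varrho(mm')\lle M^2(R^{-1/2}+M^{-1/2})$. Summing over $l$ finishes the proof.
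\end{proof}

\section{Proof of Theorem~\ref{T:mean}}\label{S:mean}

In this section $X=4qMNT$. For fixed $m$, the sum over $n$ has mean square $O(N(1+N/T))$. If $\beta M\leq1$, Cauchy's inequality therefore suffices. Otherwise, apply van der Corput's inequality in $m$ with $\lceil\beta M\rceil$ shifts, and integrate against $\Lambda(t/T)/T$. The quantity to be estimated is then
\begin{equation}\label{E:vdc}
\ll M^2NY+\beta^{-1}|\Sigma|\,,
\end{equation}
where
$$
\Sigma=\sum_{0<h<\beta M}\sum_k\sum_{n,m}\xi(n+k,m+h)\overline{\xi(n,m)}\leg{n+k}{m+h}\leg nm\Omega_{k,h}(n,m)\,.
$$
The weight $\Omega_{k,h}$ is the product of $1-h/\lceil\beta M\rceil$, four factors coming from $w_1,w_2$, and
$$
\hat\Lambda\big(T\log(1+k/n)+T\lambda\log(1+h/m)\big)\,.
$$
We need three properties of this weight.
\begin{enumerate}
\item[(i)] It has total variation $O(1)$ along any line in the $(n,m)$-plane.
\item[(ii)] On its support, $k\ll\beta N$, and so $hn-km\ll Q:=\beta MN$.
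\item[(iii)] On its support, the values of $h$, $m$, and $hn-km$ confine $k$ to an interval of length $O(N/T)$.
\end{enumerate}
For (i), the argument of $\hat\Lambda$ has a rational derivative of bounded degree along the line, so it has $O(1)$ intervals of monotonicity. On the support, $k/n=\vartheta+O(1/T)$ with $\vartheta=(1+h/m)^{-\lambda}-1\ll\beta$. This gives (ii), and also
$$
k(h-m\vartheta)=\vartheta(hn-km)+O(hN/T)\,.
$$
Since $\lambda\neq-1$, we have $|h-m\vartheta|\asymp h$, and (iii) follows.

Write $(k,h)=g(k_0,h_0)$ with $k_0,h_0$ coprime, and put $c=h_0n-k_0m\ll Q/g$. If $c=0$, then $(n,m)$ determines $(k_0,h_0)$, and $g\ll\beta\gcd(n,m)$. These terms contribute $\lle\beta MN$ to $\Sigma$, which is acceptable.

Now fix $g$, $c\neq0$, and a dyadic range $H\leq h_0<2H$, where $H\leq\beta M/g$. There are $I\ll H\beta N$ vectors $(k_0,h_0)$. For each of them we use the coordinate $x$ of Lemma~\ref{L:line}, with $0\leq\alpha<h_0$. The shift by $(k,h)$ becomes $x\mapsto x+g$. Hence, up to a factor of period $8$, the product of the two symbols is $\leg{x(x+g)}{c_1}$. The point is that this function is the same for every $(k_0,h_0)$. Our terms thus form a sum as in Lemma~\ref{L:fourier}, with period $8q$ and $L\asymp|c|+M/H$.

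To find $G$, we count the $(k_0,h_0)$ whose weight is nonzero at a given $x$. We have
$$
\Big|\frac\alpha{h_0}-\frac xc\Big|=\frac m{h_0|c|}\leq\frac{2M}{H|c|}\,.
$$
The reduced fractions $\alpha/h_0\in[0,1)$ are $\gg H^{-2}$ apart, so there are $\ll J:=\min(H^2,1+MH/|c|)$ possibilities. Each determines $m$ and $k_0\bmod h_0$. By (iii), it leaves $O(1+N/(gHT))$ values of $k_0$. Hence
$$
GI\ll J\beta N\Big(H+\frac N{gT}\Big)\ll\frac{J\beta^2MN(1+Y)}g\,.
$$
Since $\beta N\geq1$, we also have
$$
LJ^{1/2}\ll|c|+(|c|MH)^{1/2}+M\ll Q(1+M/N)^{1/2}\,.
$$
Finally, $|c|/c_0$ is a divisor of $2g$ times a squarefull number. Therefore $\sum_{0<|c|\ll Q/g}c_0^{-1/2}\lle(Q/g)^{1/2}$. Summing the bound of Lemma~\ref{L:fourier} over $c$, $H$, and $g$, we see that the terms with $c\neq0$ contribute
$$
\lle Q^{3/2}\big(q\beta^2M(M+N)(1+Y)\big)^{1/2}\sum_{g\leq\beta M}\frac1g
$$
to $\Sigma$. Inserting this in (\ref{E:vdc}) proves the theorem.

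\section{Proof of Theorem~\ref{T:1}}\label{S:proof}

We first deduce a fourth bound for $B$. Suppose that $\max(1/K,1/T)\leq\beta\leq1$ and $Y_0:=\max(1,K/T)/(\beta D)\leq1$. We claim that
\begin{equation}\label{E:d}
\langle B\rangle\lle Y_0+\beta^{3/2}\sqrt{RK(D+K)}\,.
\end{equation}
In $A_l$ write $m=lm_0$ with $(m_0,l)=1$, and use $\mu^2(m_0)=\sum_{j^2\mid m_0}\mu(j)$. Each $j$ gives a sum as in Theorem~\ref{T:mean}, with $N=K$, $M=D/(lj^2)$, $q=8rlj$, and $Y\ll lj^2Y_0$. After normalization, its mean square is $\lle(lj^2)^{-1}$ times the right side of (\ref{E:d}). Minkowski's inequality in $j$ and summation over $l$ prove the claim.

\subsection{Low frequencies}

Let $X\leq x\leq2X$ and $T_0=X^\eps$. Define the Schwartz function $\phi$ by $\int\phi(y)e^{-ity}dy=U(|t|)$, and put $\kappa(y)=1_{y\geq0}-\int_{-\infty}^y\phi$. Then $\kappa$ decays rapidly, and
$$
f(y)=1_{y\geq0}-\kappa(T_0y)U(|y|)
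$$
is smooth, with $f'$ supported in $[-2,2]$. The entire function $h(s)=\int f'(y)e^{-sy}dy$ is $\ll_A(1+|t|/T_0)^{-A}$ in vertical strips. Moreover, $h(s)-1$ is negligible for $|s|\leq2$, because $\int\phi=1$ and all higher moments of $\phi$ vanish. Lemma~\ref{L:cont} therefore gives
\begin{align}
\nonumber\sum_n\Phi_nf\Big(\log\frac xn\Big)&=\frac1{2\pi i}\int_{(2)}\Phi(s)h(s)x^s\frac{ds}s\\
\label{E:low}&=2Cx+x^{1/2}P_0(\log x)+O(X^{7/16+O(\eps)})\,,
\end{align}
where $P_0$ is a fixed quadratic polynomial with leading coefficient $c_V/3$. With (\ref{E:fields}), this produces the main terms of Theorem~\ref{T:1}. The leading coefficient of $P$ is $\frac12(\frac13-3)c_V=-\frac43c_V$, as stated.

\subsection{High frequencies}\label{S:high}

It remains to bound $\sum\Phi_n\kappa(T_0\log\frac xn)U(|\log\frac xn|)$. Expanding Lemma~\ref{L:formula}, we write $n=2^jn_1n_2(m_1m_2ru)^2$ with $j$ bounded. Here $u$ comes from $1/L(2s,\psi_0)$ and $r$ from the denominator in $\Psi$. We absorb $2^j$ into $x$.

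Use $W$ to localize $n_i,m_i,r,u$ at powers of two $N_i,D_i,R,V$, and put $N=N_1N_2$ and $D=D_1D_2$. The term omitted from $\Psi$ accounts exactly for the boxes with $D=1$, which we discard when $\psi_1=\psi_2$. Only the $\lle1$ boxes with
\begin{equation}\label{E:size}
N(DRV)^2\asymp X
\end{equation}
occur, and in these the factor $U$ can be removed with negligible error.

For $T_1=2^JT_0$ we have
$$
\kappa(T_0y)=\kappa(T_1y)+\sum_{T=2T_0,4T_0,\dots,T_1}\frac i{2\pi}\int W\Big(\frac{|t|}T\Big)e^{-ity}\frac{dt}t\,.
$$
Fix the smaller of $n_1n_2$ and $m_1m_2ru$ and sum over the other. This shows that the first term contributes
\begin{equation}\label{E:tail}
\lle NDRV/T_1+\min(N,DRV)\ll(XN)^{1/2}/T_1+X^{1/3}\,.
\end{equation}
The term indexed by $T$ contributes
$$
E_T(x)=DRV\sqrt N\,\frac i{2\pi}\int W\Big(\frac{|t|}T\Big)F(t)x^{-it}\frac{dt}t\ll X^{1/2}\langle|F|\rangle\,,
$$
where
\begin{multline*}
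F(t)=\frac1{VR}\sumf_u\mu(u)u^{2it}W\Big(\frac uV\Big)\sumf_r\mu(r)\psi_1\psi_2(r)r^{2it}W\Big(\frac rR\Big)\\
\times\sumf_l\mu(l)A_l^{(1)}(r,t)A_l^{(2)}(r,t)\,.
\end{multline*}
Here $A^{(i)}$ is the sum of \S\ref{S:sums} with data $\psi_i,a_i,D_i$, with $K=N_i$ and $\lambda=2$, and with $w_1=w_2=W$.

We can shorten the sum over $n_i$. In the Mellin integral for $S_m$, move to $\Re z=-1$, apply (\ref{E:FE}), and split the dual series dyadically. The pieces of length $K_i>X^\eps D_iT/N_i$ are negligible, as one sees by moving far to the left. For the others we return to $\Re z=\frac12$. Up to a negligible error, $S_m(t)$ equals
\begin{equation}\label{E:dual}
\sum_{K_i}\frac1{2\pi}\int\widetilde W(\tfrac12+iy)N_i^{iy}\gamma(\tfrac12+iy-it)\sum_n\frac{\psi_i\chi_m(n)}{\sqrt n}\Big(\frac mn\Big)^{it-iy}W\Big(\frac n{K_i}\Big)dy\,.
\end{equation}
Since $|\gamma|=1$ on this line, $A^{(i)}$ is a superposition of sums of the same type, evaluated at $-t$, with $\lambda=-3$. The dependence of their weights on $y$ is absorbed by the decay of $\widetilde W$.

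We use (\ref{E:dual}) if $N_i^2>D_iT$, and keep $K_i=N_i$ otherwise. By (\ref{E:mob}) and Cauchy's inequality, $|F|$ is then bounded by a superposition, of total mass $\lle1$, of functions
\begin{equation}\label{E:F}
V^{-1/8}(B_1B_2)^{1/2}\qquad\text{with}\quad K_i\lle\min(N_i,D_iT/N_i)\,.
\end{equation}

\subsection{Combining the bounds}\label{S:comb}

Put $\delta=1/63$ and choose $T_1\asymp X^\delta N^{1/2}$, so that (\ref{E:tail}) is $\lle X^{1/2-\delta}$. We must prove the same bound for $E_T$.

Suppose first that $D\leq X^{4\delta}$. Applying (\ref{E:mob}) to both $u$ and $r$, and then (\ref{E:S}), gives $\langle|F|\rangle\lle(RV)^{-1/8}$. So we may assume $RV\leq X^{8\delta}$. Insert (\ref{E:dual}) for both $i$, discard the negligible ranges $|y|>T/4$, and integrate over $t$ first. The factors at $2$ in $\gamma$ are absolutely convergent series in $2^{\pm it}$. By Stirling's formula, the product of the two gamma quotients has a phase with second derivative of size $\asymp1/T$. All other phases are linear in $t$. The second derivative test saves $T^{1/2}$, and estimating the sums trivially gives
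$$
E_T\lle\Big(\frac{XK_1K_2}T\Big)^{1/2}\lle\Big(\frac{XDT_1}N\Big)^{1/2}\ll X^{1/4}(X^\delta D^2RV)^{1/2}\leq X^{1/4+17\delta/2}\,.
$$
This is acceptable for any $\delta\leq1/38$.

Now let $D>X^{4\delta}$ and consider one function (\ref{E:F}). In the rest of this proof, $d_i,k_i,n_i,r,t,v$ denote the logarithms to base $X$ of $D_i,K_i,N_i,R,T,V$, and we suppress terms $O(\eps)$. Let $b_i\geq0$ be the best exponent for which (\ref{E:a})--(\ref{E:c}) and (\ref{E:d}) give $\langle B_i\rangle\lle X^{-b_i}$, with sums replaced by maxima. It suffices to show that
\begin{equation}\label{E:goal}
b_1+b_2+v/4\geq2\delta\,.
\end{equation}
This is clear if $d_i\leq2b_i$ for both $i$. We may therefore assume $d_1>2b_1$.

Drop the index for a moment. By (\ref{E:b}) we have $d-k\leq b$, so $n\leq d+t-k\leq t+b$. Suppose that $d>2b$. Then $k>b$, and (\ref{E:a}) gives $r\leq b$. Put $\tau=t-k$. From $2k\leq k+n\leq d+t$ and (\ref{E:c}) we obtain
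\begin{equation}\label{E:tau}
-b\leq k-d\leq\tau\leq b-r/2\,.
\end{equation}
Let $\tau^-=\max(0,-\tau)$. By (\ref{E:tau}), any $\beta$ slightly larger than $X^{b+\tau^--d}$ is allowed in (\ref{E:d}), and it makes $Y_0<X^{-b}$. By the definition of $b$, the second term of (\ref{E:d}) must then have exponent at least $-b$:
$$
3(b+\tau^--d)+r+k+\max(d,k)\geq-2b\,.
$$
Using $k\leq d+\tau$, we deduce that $d\leq5b+r+2|\tau|\leq8b$. Also $n\leq d+\tau$ and $t\leq d+2\tau$. Hence
\begin{equation}\label{E:Q}
r+d+\tfrac12(n+t)\leq r+2d+\tfrac32\tau\leq10b+3r+4|\tau|+\tfrac32\tau\,.
\end{equation}
By (\ref{E:tau}), the right side is at most $\frac{31}2b+\frac14r\leq\frac{63}4b$ if $\tau\geq0$, and at most $\frac{31}2b$ if $\tau<0$.

We apply (\ref{E:Q}) to the first index. For the second we use $d_2\leq8b_2$ and $n_2\leq t+b_2$, which hold whether or not $d_2>2b_2$. Then (\ref{E:size}) gives
$$
\tfrac12=v+r+d_1+d_2+\tfrac12(n_1+n_2)\leq v+\tfrac{63}4b_1+\tfrac{17}2b_2\leq\tfrac{63}4\big(b_1+b_2+\tfrac v4\big)\,.
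$$
This is (\ref{E:goal}), and Theorem~\ref{T:1} follows.

\begin{remark}
Remark~1 of~\cite{MT} observes that $P$ would have leading coefficient $-\frac32c_V$ if the count of towers had error $O(X^{1/2}\log X)$. In fact the towers contribute $\frac13c_VX^{1/2}(\log X)^2$, which explains the value $-\frac43c_V$.
\end{remark}

\section{Proof of Theorem~\ref{T:3}}

We keep (\ref{E:low}) and the decomposition of \S\ref{S:high}, but take $T_1\asymp X$. Then (\ref{E:tail}) is $\lle X^{1/3}$. Plancherel's theorem gives $\int_0^\infty|E_T(x)|^2dx/x\ll XT^{-1}\langle|F|^2\rangle$. So we need to show that
\begin{equation}\label{E:ms}
\langle|F|^2\rangle\lle TX^{-1/8}\,.
\end{equation}

Suppose that $D\geq R^2$. For each factor in (\ref{E:F}) we claim that
$$
\langle B_i^2\rangle\leq\langle B_i\rangle\sup B_i\lle T^{3/4}K_i^{1/4}D_i^{-1}\lle TD_i^{-3/4}N_i^{-1/4}\,.
$$
If $K_i\leq T$, this follows from $\langle B_i\rangle\lle1$ and the pointwise bound in (\ref{E:b}). If $K_i>T$, the two bounds in (\ref{E:b}) give $K_i^2/D_i^2\lle T/D_i$, which is enough. Hence $\langle|F|^2\rangle\lle T(V^2D^3N)^{-1/8}$, and (\ref{E:ms}) follows from (\ref{E:size}).

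Suppose instead that $D<R^2$. Restore the condition $(m_1,m_2)=1$, place the sum over $r$ innermost, and apply Cauchy's inequality in $(m_1,m_2)$. Lemma~\ref{L:moll} gives
$$
|F(t)|^2\lle(RV)^{-1/4}D^{-3/8}T^{1/8}\prod_{i=1}^2\frac1{D_i}\sumf_{m\leq2D_i}|S^{(i)}_m(t)|^2\,.
$$
Use the pointwise bound in (\ref{E:S}) for one factor and the average bound for the other. This gives $\langle|F|^2\rangle\lle T^{5/8}(R^2V^2D^3)^{-1/8}$. By (\ref{E:dual}), $F$ is negligible unless $N\lle DT^2$. In that case $X\lle R^2V^2D^3T^2$, and (\ref{E:ms}) follows again.

\section{Proof of Theorem~\ref{T:4}}

Under GRH, $\sum_{c\leq y}\theta(c)c^{iu}\lle y^{1/2}$ for nonprincipal $\theta$, and the same holds for the sum over odd squarefree $c$. We use this to replace (\ref{E:d}), for the same $\beta$, by
\begin{equation}\label{E:dGRH}
\langle B\rangle\lle Y_0+\beta(D/R)^{1/2}\,.
\end{equation}
Apply van der Corput's inequality directly to each $A_l$, as in \S\ref{S:mean} with $(N,M,T)$ replaced by $(K,D,2T)$. Then sum over $l$ and $r$. Since $\varrho(mm')\lle R^{-1/2}$ for distinct odd squarefree $m,m'$, we obtain
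$$
\langle B\rangle\lle Y_0+\frac{R^{-1/2}}{\beta D^2K}\sum_{m\asymp D}\sum_{0<h<\beta D}|\Sigma_{m,h}|\,,
$$
where $m$ and $m+h$ are odd and squarefree, and
$$
\Sigma_{m,h}=\sum_{k,n}\psi\chi_m(n)\,\psi\chi_{m+h}(n+k)\,\Omega_{k,h}(n,m)\,.
$$

Put $g=(m,h)$, $c=(hn-km)/g$, and $\chi=\chi_{m(m+h)/g^2}$. The conductor of $\chi$ exceeds $1$ and is prime to $8h$. Up to a fixed sign, the product of the characters is $\chi(c)\,\psi\chi_g(n(n+k))$. For fixed $k$, the variable $c$ runs over $8g$ classes modulo $8h$, and the last factor is constant on each. Hence
$$
\Sigma_{m,h}=\sum_{j\bmod8h}\ \sum_{c\equiv j}\chi(c)f_j(c)\,.
$$
By (i)--(iii), the smooth functions $f_j$ are supported in $|c|\leq L$ with $L\asymp\beta DK/g$. They are bounded by $G\ll1+gK/(hT)$, and their total variations sum to $I\ll g\beta K$.

As $\chi(0)=0$, we may treat each sign of $c$ separately and cut $f_j$ off smoothly below $1$. Take $c>0$. The argument of Lemma~\ref{L:fourier}, in the variable $\log c$, gives
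$$
\sum_j\int_{y\leq1+|u|\leq2y}|\widetilde f_j(iu)|^2du\lle GI/y\,,
$$
and values of $u$ beyond a large power of $X$ may be ignored. Next group the classes $j$ by $(j,8h)$. Orthogonality of characters and GRH then give
$$
\sum_j\Big|\sum_{0<c\leq L,\ c\equiv j}\chi(c)c^{-iu}\Big|^2\lle L\,.
$$
By Mellin inversion and Cauchy's inequality,
$$
\Sigma_{m,h}\lle(GIL)^{1/2}\ll\beta KD^{1/2}\big(1+gK/(hT)\big)^{1/2}\,.
$$
The last factor is $\lle1$ on average over $m$ and $h$, because $Y_0\leq1$. This proves (\ref{E:dGRH}).

Now repeat \S\ref{S:comb} with $\delta=1/42$. When $d>2b$, the same choice of $\beta$ in (\ref{E:dGRH}) gives $d\leq4b-r+2\tau^-\leq6b$. The middle expression in (\ref{E:Q}) is then at most $8b+4\tau^-+\frac32\tau\leq\frac{21}2b$. Therefore
$$
\tfrac12\leq v+\tfrac{21}2b_1+\tfrac{13}2b_2\leq\tfrac{21}2\big(b_1+b_2+\tfrac v4\big)\,,
$$
which is (\ref{E:goal}). This proves Theorem~\ref{T:4}.

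\end{document}
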